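\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\hA}{\widehat A}
\newcommand{\RG}{\mathrm R\Gamma}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\theoremstyle{plain}
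\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{quest}[equation]{Regularity Question}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\begin{document}

\title{Hochschild homology, singularity categories and $K$-regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a character from a linearized form of Nil $K$-theory to
topological Hochschild homology, and show that its cofiber is invariant
under nilpotent extensions and satisfies $cdh$-descent. Applying this to
singularity categories, we prove that a $K_2$-regular Noetherian ring
which is locally a complete intersection is regular, in every dimension
and every characteristic, including mixed characteristic. We also prove
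that any $K_{d+2}$-regular Noetherian ring of dimension $d$ is regular.
\end{abstract}

\maketitle

\section*{Introduction}

Singularities tend to destroy the homotopy invariance of algebraic
$K$-theory. A ring $A$ is called \emph{$K_n$-regular} if
$K_n(A)\to K_n(A[t_1,\dots,t_s])$ is bijective for every $s$. Regular
Noetherian rings have this property for all $n$, by the work of Bass and
Quillen. In 1979, Vorst \cite{Vorst} showed that a $K_2$-regular affine
curve over a field is regular, and conjectured that in dimension $d$ the
same conclusion follows from $K_{d+1}$-regularity. The version without a
ground field also goes back to \cite{Vorst}, and is Question~D of
\cite{KST}.

\begin{quest}\label{q:reg}
Let $A$ be an excellent Noetherian ring of dimension $d$. If $A$ is
$K_{d+1}$-regular, must $A$ be regular?
\end{quest}

Corti\~nas, Haesemeyer and Weibel \cite{CHW} proved Vorst's conjecture in
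characteristic $0$. Building on work of Geisser and Hesselholt \cite{GH},
Kerz, Strunk and Tamme \cite{KST} proved a version in characteristic $p$,
in which $d$ is replaced by the $p$-dimension. In mixed characteristic
they treated rings of dimension one with perfect residue fields of odd
characteristic.

More recently, Haesemeyer and Weibel \cite{HW} took up the problem of
finding the best bound, and improved $d+1$ for local complete
intersections over a field of characteristic $0$. For these, Shen
\cite{Shen} showed by Hodge-theoretic methods that $K_2$-regularity
already implies smoothness. The same is true of toric varieties in
characteristic $0$ \cite{HHW}. Our main result determines the best bound
for all complete intersections.

\begin{thm}\label{thm:main}
Let $A$ be a Noetherian ring whose local rings are complete
intersections. If $A$ is $K_2$-regular, then $A$ is regular.
\end{thm}

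There is no hypothesis on the characteristic, the residue fields or the
dimension, and $A$ need not be excellent. The number $2$ cannot be lowered
(see \ref{ex:sharp}). Our methods apply to other singularities as well:

\begin{thm}\label{thm:intro}
Let $A$ be a Noetherian local ring of dimension $d$ which is not regular.
\begin{enumerate}
\item Suppose that the singularity is isolated and that $\hA\cong Q/(f)$,
where $Q$ is a Noetherian local ring and $f\in\fm_Q^2$ is a
nonzerodivisor. Then $A$ is not $K_2$-regular. If its depth is even, it is
not $K_1$-regular (see \ref{thm:embdef}).
\item If the singularity is isolated and has embedding dimension $d+1$,
then $A$ is not $K_2$-regular (see \ref{thm:codim1}).
\item In all cases, $A$ is not $K_{d+2}$-regular (see \ref{thm:general}).
\end{enumerate}
\end{thm}

By (3), \emph{a Noetherian ring is regular if and only if it is
$K_n$-regular for all $n$}. Question \ref{q:reg} has a positive answer for
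local complete intersections, by Theorem \ref{thm:main} if $d\ge1$ and by
(1) if $d=0$. For general rings our bound exceeds the one in
\ref{q:reg} by one, and we do not close this gap.

The method comes from the paper \cite{CHSW} of Corti\~nas, Haesemeyer,
Schlichting and Weibel. They showed that the fiber of the Chern character,
which is insensitive to nilpotents, satisfies $cdh$-descent, and used this
to express the obstruction to homotopy invariance through cyclic homology
\cite[4.6 and 5.5]{CHSW}. We carry this idea over to arbitrary ground
rings and to noncommutative spaces. The obstruction is replaced by a
Goodwillie derivative $\cN$, which maps to $THH$, and the cofiber of this
map takes the place of infinitesimal $K$-theory. Applied to a free dg
algebra, its nilpotent invariance says that the trace of any endomorphism
of positive degree comes from $\cN$. The singularity category of a
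complete intersection has such an endomorphism, of degree $1$ or $2$, with
nonzero trace.

Section 1 defines $\cN$, and Section 2 constructs the character and
proves descent for its cofiber. In Section 3 we find nonzero traces in
singularity categories, and in Section 4 we move them into positive
degrees and prove Theorem \ref{thm:main}. Section 5 uses descent for a
closed cover to handle embedding codimension one. The general case, which
needs a transfer computation, is the subject of Section 6.

\medskip
\noindent{\bf Notation}
\smallskip

Rings are commutative. An \emph{algebra} over a ring $\Lambda$ is an
associative dg algebra. A \emph{category} over $\Lambda$ is a small
idempotent complete $\Lambda$-linear stable $\infty$-category. We evaluate
invariants of categories on an algebra or a scheme by way of its perfect
complexes. An invariant is \emph{localizing} if it takes sequences which
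are exact up to direct factors to fiber sequences. Examples are
nonconnective $K$-theory and $THH$ \cite{Sch,BM}.

Tensor products are derived and degrees are homological. A spectrum is
\emph{$n$-connective} if $\pi_i=0$ for $i<n$. For a category $\cC$ over
$\Lambda$ and a complex $M$ of $\Lambda$-modules, we put
$THH(\cC;M)=THH(\cC)\otimes_\Lambda M$. For an object $X$ of $\cC$ there is
a canonical map $\tr\colon\cC(X,X)\to THH(\cC)$.

For a ring map $R\to B$, we write $HH(B/R)=THH(B)\otimes_{THH(R)}R$ for
derived Hochschild homology, and we omit $R$ when it is $\Z$. If $B=R/I$
then $HH_1(B/R)=0$ and $HH_2(B/R)=I/I^2$.

A category $\cC$ is called \emph{$K_n$-regular} if
$K_i(\cC)\to K_i(\cC\otimes\Z[t_1,\dots,t_s])$ is bijective for all $s$ and
all $i\le n$. For rings this agrees with the earlier definition, because a
$K_n$-regular ring is $K_{n-1}$-regular. Moreover, localizations of a
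$K_n$-regular ring are $K_n$-regular. For both facts see \cite{Vorst} and
\cite[V.8]{Kbook}.

A Noetherian local ring $(A,\fm,k)$ has an \emph{isolated singularity} if
it is not regular but $A_\fp$ is regular for all $\fp\ne\fm$. We write
$\hA$ for the completion, and $\Perf_\fm(A)$ for the category of perfect
complexes supported at $\fm$.

\section{Linearized Nil $K$-theory}

In this section we convert $K_n$-regularity into a connectivity statement.
Fix a ring $\Lambda$ and a category $\cC$ over $\Lambda$.

Let $\mathrm{Aug}$ be the $\infty$-category of augmented simplicial
commutative $\Lambda$-algebras. It is freely generated under sifted
colimits by the polynomial rings $\Lambda[t_1,\dots,t_s]$. For $S$ in
$\mathrm{Aug}$ put
\[
\widetilde K_\cC(S)=\fib\bigl(K(\cC\otimes_\Lambda S)\to K(\cC)\bigr).
\]
Let $\Phi_\cC$ be the functor on $\mathrm{Aug}$ which preserves sifted
colimits and agrees with $\widetilde K_\cC$ on polynomial rings. Since it
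is a left Kan extension, there is a natural map
$\Phi_\cC\to\widetilde K_\cC$.

If $M$ is a connective complex of $\Lambda$-modules, the trivial
square-zero extension $\Lambda\oplus M$ belongs to $\mathrm{Aug}$. For a
functor $G$ from $\mathrm{Aug}$ to spectra with $G(\Lambda)=0$, we form the
(shifted) Goodwillie derivative
\[
\partial G(M)=\colim_m\ \Omega^{m+1}G(\Lambda\oplus M[m]).
\]

\begin{defn}
We set $\cN(\cC;M)=\partial\Phi_\cC(M)$ and $\cN(\cC)=\cN(\cC;\Lambda)$.
Their homotopy groups are written $\cN_i$.
\end{defn}

\begin{prop}\label{prop:N}
Let $M$ be a connective complex of $\Lambda$-modules.
\begin{enumerate}
\item The invariant $\cN(-;M)$ is localizing.
\item If $\cC$ is $K_n$-regular, then $\cN(\cC;M)$ is $n$-connective. In
particular, $\cN(-;M)$ vanishes on regular Noetherian rings.
\item Let $x\in\Lambda$. If $\cC$ is $\Lambda[1/x]$-linear and $M[1/x]=0$,
then $\cN(\cC;M)=0$.
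\end{enumerate}
\end{prop}

\begin{proof}
Each $\cC\mapsto\widetilde K_\cC(S)$ is localizing, and colimits of spectra
preserve fiber sequences. This gives (1).

In (2), the spectrum $\Phi_\cC(S)$ is $(n+1)$-connective for polynomial
$S$, and hence for all $S$. Let $L_\bullet$ be the reduced free simplicial
abelian group on $\Delta^m/\partial\Delta^m$. Then $\Lambda\oplus M[m]$ is
the realization of $\Lambda\oplus(M\otimes L_\bullet)$, so
$\Phi_\cC(\Lambda\oplus M[m])$ is the realization of
$\Phi_\cC(\Lambda\oplus(M\otimes L_\bullet))$. The terms of this simplicial
spectrum are $(n+1)$-connective, and they vanish in simplicial degrees
below $m$. The realization is therefore $(n+1+m)$-connective. Now apply
$\Omega^{m+1}$ and take the colimit.

For (3), let $\Phi'_\cC$ be the functor defined in the same way over
$\Lambda[1/x]$. Then $\Phi_\cC(S)\simeq\Phi'_\cC(S[1/x])$, since both sides
preserve sifted colimits and they agree on polynomial rings. For
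$S=\Lambda\oplus M[m]$ we have $S[1/x]=\Lambda[1/x]$, so the right side is
zero.
\end{proof}

The following corollary lets us complete without assuming excellence.

\begin{cor}\label{cor:compl}
Let $A$ be a $K_n$-regular local ring with an isolated singularity.
\begin{enumerate}
\item The category $\Perf_\fm(\hA)$ is $K_n$-regular.
\item Suppose that $\hA$ is a quotient of a Noetherian local ring
$\Lambda$, and that $M$ is a $\Lambda$-module of finite length. Then
$\cN(\hA;M)$ is $n$-connective.
\end{enumerate}
\end{cor}

\begin{proof}
The punctured spectrum of $A$ is regular, so its $K$-theory is homotopy
invariant. By the localization sequence, $\Perf_\fm(A)$ is $K_n$-regular.
This category is equivalent to $\Perf_\fm(\hA)$ by \cite[2.6.3]{TT}, which
proves (1).

The punctured spectrum $U$ of $\hA$ is covered by finitely many schemes
$\Spec\hA[1/x]$ with $x\in\fm_\Lambda$. Localizing invariants satisfy
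Zariski descent, so $\cN(U;M)=0$ by \ref{prop:N}(3). Hence
$\cN(\hA;M)\simeq\cN(\Perf_\fm(\hA);M)$, and \ref{prop:N}(2) applies.
\end{proof}

\section{Descent for the cofiber of the character}

In this section we map $\cN$ to $THH$ and prove the analogue of
\cite[4.6]{CHSW}.

Giving $M$ weight one makes $THH(\cC\otimes_\Lambda(\Lambda\oplus M))$ a
graded spectrum. Its weight one summand is $S^1_+\wedge THH(\cC;M)$, as one
sees from the cyclic bar construction. The Dennis trace, followed by the
projection onto this summand and the collapse $S^1_+\to S^1$, is a map
\[
\widetilde K_\cC(\Lambda\oplus M)\to\Sigma\,THH(\cC;M).
\]
It is natural in $\cC$ and $M$, and its target is exact in $M$. It
therefore induces a map $\partial\widetilde K_\cC(M)\to THH(\cC;M)$. The
following is the identification of stable $K$-theory with $THH$; see
\cite{DM} and \cite[\S5.3]{DGM}.

\begin{thm}[Dundas--McCarthy]\label{thm:DM}
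If $B$ is a connective algebra and $M$ is connective, then
$\partial\widetilde K_B(M)\to THH(B;M)$ is an equivalence.
\end{thm}

\begin{defn}
The \emph{character} $\ch\colon\cN(\cC;M)\to THH(\cC;M)$ is the composite
$\partial\Phi_\cC(M)\to\partial\widetilde K_\cC(M)\to THH(\cC;M)$. We write
$\cH(\cC;M)$ for its cofiber.
\end{defn}

A map $\varphi\colon B\to B'$ of connective algebras is a \emph{nilpotent
extension} if $\pi_0\varphi$ is onto and has nilpotent kernel. We write
$K(\varphi)$ for the fiber of $K(B)\to K(B')$, and similarly for other
invariants.

\begin{lem}\label{lem:sifted}
If $\varphi$ is a nilpotent extension, then the functor
$S\mapsto K(\varphi\otimes_\Lambda S)$ on $\mathrm{Aug}$ preserves sifted
colimits.
\end{lem}

\begin{proof}
Each $\psi=\varphi\otimes_\Lambda S$ is a nilpotent extension. It is enough
to check the assertion rationally and modulo each prime $\ell$.
Goodwillie's theorem \cite{Goodw} gives a natural equivalence
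$K(\psi)\otimes\Q\simeq\Sigma HC(\psi\otimes\Q)$, and cyclic homology
preserves sifted colimits of algebras. The Dundas--Goodwillie--McCarthy
theorem \cite[7.0.0.2]{DGM} gives $K(\psi)/\ell\simeq TC(\psi)/\ell$, and
$TC/\ell$ preserves sifted colimits of connective ring spectra by
\cite[2.15]{CMM}.
\end{proof}

\begin{thm}\label{thm:descent}
For connective $M$, the invariant $\cH(-;M)$ is localizing and takes
nilpotent extensions to equivalences. It takes Milnor squares to cartesian
squares, and it satisfies $cdh$-descent.
\end{thm}

\begin{proof}
It is localizing because $\cN(-;M)$ and $THH(-;M)$ are. Let $B\to B'$ be a
nilpotent extension, and consider the map
\[
\fib(\Phi_B\to\Phi_{B'})\longrightarrow
\fib(\widetilde K_B\to\widetilde K_{B'})
\]
of functors on $\mathrm{Aug}$. It is an equivalence on polynomial rings.
The source preserves sifted colimits by definition, and the target does by
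Lemma \ref{lem:sifted}. Hence it is an equivalence. Applying $\partial$ and
Theorem \ref{thm:DM}, we find that $\ch$ is an equivalence on the relative
terms. This says that $\cH(B;M)\simeq\cH(B';M)$.

Taking $B'=\pi_0B$ shows that $\cH(-;M)$ is a truncating invariant in the
sense of Land and Tamme. Every truncating invariant satisfies excision and
$cdh$-descent \cite[3.3 and A.2]{LT}; for the $\Lambda$-linear setting see
\cite[1.18]{LT}.
\end{proof}

\begin{cor}\label{cor:lift}
The following classes lie in the image of $\ch$:
\begin{enumerate}
\item every element of the kernel of $THH_i(B;M)\to THH_i(B';M)$, where
$B\to B'$ is a nilpotent extension;
\item the class $\tr(\nu)\in THH_j(\cC)$, for any object $X$ of any
category $\cC$ and any $\nu\in\pi_j\cC(X,X)$ with $j\ge1$.
\end{enumerate}
\end{cor}

\begin{proof}
A class as in (1) vanishes in $\pi_i\cH(B';M)=\pi_i\cH(B;M)$. For (2), let
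$B=\Lambda\langle u\rangle$ be the free algebra on a cycle of degree $j$.
There is a functor $\Perf(B)\to\cC$ sending $B$ to $X$ and $u$ to $\nu$.
Since $j\ge1$, the augmentation $B\to\Lambda$ is a nilpotent extension. It
kills $\tr(u)$, so (2) follows from (1) and the naturality of $\ch$.
\end{proof}

\begin{rem}
The groups $\cN_*$ play the part of the typical pieces of $NK_{*+1}$ in
\cite{CHWW}, and $\cH$ that of $cdh$-fibrant Hochschild homology. In
characteristic $0$, Konovalov \cite{Kon} has extended the latter to stable
categories. We will not need a comparison with either construction.
\end{rem}

\section{Traces in singularity categories}

In this section $(A,\fm,k)$ is any Noetherian local ring, and
$\Lambda=\Z$. Let $\cD$ be the category of complexes of $A$-modules whose
total homology has finite length, and let $\cP=\Perf_\fm(A)$. The
\emph{singularity category} $\cS$ (with support at $\fm$) is the idempotent
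completion of $\cD/\cP$.

We show that every nonperfect object of $\cD$ has an endomorphism in $\cS$
with nonzero trace. For Gorenstein rings the underlying pairing is that of
Auslander--Reiten duality (see \cite{Buch}); we give a direct argument for
the part of it that we need.

\begin{lem}\label{lem:shift}
We have $\cN_j(\cS)\cong\cN_{j-1}(\cP)$ for all $j$.
\end{lem}

\begin{proof}
Write $t=(t_1,\dots,t_s)$. The category $\cD\otimes\Z[t]$ is the thick
subcategory of $D^b(A[t])$ generated by $k[t]$. As $k[t]$ is regular, this
is the bounded derived category of finitely generated $\fm$-power torsion
$A[t]$-modules. Its $K$-theory is $K(k[t])\simeq K(k)$, by d\'evissage and
the vanishing of the negative $K$-groups of Noetherian abelian categories
\cite{Sch}. Thus $\cD$ is $K_n$-regular for all $n$. By Proposition
\ref{prop:N}, $\cN(\cD)=0$ and $\cN(\cS)\simeq\Sigma\cN(\cP)$.
\end{proof}

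For $X$ in $\cD$, put $X^\vee=\RHom_A(X,A)$. The complex
$X^\vee\otimes_AX$ is supported at $\fm$, so evaluation lifts uniquely to a
map $\ev\colon X^\vee\otimes_AX\to\RG_\fm A$.

\begin{lem}\label{lem:res}
For $X$ and $Y$ in $\cD$ there is a natural exact triangle
\begin{equation}\label{eq:tri}
X^\vee\otimes_AY\to\RHom_A(X,Y)\to\cS(X,Y)
\xrightarrow{\ \beta\ }(X^\vee\otimes_AY)[1].
\end{equation}
Moreover, there is a map $\res\colon THH(\cS)\to(\RG_\fm A)[1]$ such that
$\res(\tr w)=\ev(\beta w)$ for all $X$ in $\cD$ and $w\in\pi_*\cS(X,X)$.
\end{lem}

\begin{proof}
By the description of morphisms in a Verdier quotient, the fiber of
$\RHom_A(X,Y)\to\cS(X,Y)$ is the filtered colimit of
$\RHom_A(X,E)=X^\vee\otimes_AE$ over the maps $E\to Y$ with $E$ in $\cP$.
The colimit of these $E$ is $Y$, because $\cP$ compactly generates the
complexes supported at $\fm$. This gives \eqref{eq:tri}.

Regard \eqref{eq:tri} as a triangle of $A$-linear $\cD$-bimodules, with
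first term $N(X,Y)=X^\vee\otimes_AY$. Since $\cD\to\cS$ is a localization,
$\cS\otimes_\cD\cS\simeq\cS$. Hence $HH(\cS/A)$ is the Hochschild homology
of $\cD$ over $A$ with coefficients in the bimodule $\cS$. The map $\beta$
sends it to the shift of
\[
HH(\cD/A,\,N)=\int^{X\in\cD}X^\vee\otimes_AX .
\]
The natural transformation $X\to X^{\vee\vee}$ defines a map from this
coend to $A$, which is evaluation on each $X^\vee\otimes_AX$. The coend is
supported at $\fm$, so the map lifts uniquely to $\RG_\fm A$. We define
$\res$ to be the composite
\[
THH(\cS)\to HH(\cS/A)\to HH(\cD/A,\,N)[1]\to(\RG_\fm A)[1].
\]
The formula holds because $\tr$ is natural in the coefficient bimodule.
\end{proof}

\begin{prop}\label{prop:trace}
Let $\delta=\depth A$. If $X$ is in $\cD$ and is not perfect, there is a
class $w\in\pi_{1-\delta}\cS(X,X)$ such that $\tr(w)\ne0$ in
$THH_{1-\delta}(\cS)$.
\end{prop}

\begin{proof}
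The group $\Ext^\delta_A(k,A)$ is nonzero, and it is the socle of
$H^\delta_\fm(A)$. Choose a nonzero map $\sigma\colon k\to A[\delta]$, and
write $\sigma(1)\ne0$ for its class in $H^\delta_\fm(A)$.

Let $F$ be a minimal free resolution of $X$. Then $F_n\ne0$ for arbitrarily
large $n$. Choose such an $n$ for which $X[\delta]$ has no homology in
degrees $\ge n$. There are no nonzero maps from $F/F_{<n}$ to $X[\delta]$,
so the restriction
\begin{equation}\label{eq:inj}
\Ext^\delta_A(X,X)\to\Ext^\delta_A(F_{<n},X)
\end{equation}
is injective.

Choose $e\in F_n$ and $\phi\colon F_n\to k$ with $\phi(e)=1$. The complex
$\Hom_A(F,k)\otimes_AF$ computes $\RHom_A(X,k)\otimes_AX$, and its
differential is zero by minimality. So $\phi\otimes e$ is a cycle of degree
$0$. Applying $\sigma$ to it gives a class
\[
\alpha\in\pi_{-\delta}(X^\vee\otimes_AX)\qquad\text{with}\qquad
\ev(\alpha)=\pm\sigma(1)\ne0 .
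\]
Since $\phi$ vanishes on $F_{<n}$, the image of $\alpha$ in
$\pi_{-\delta}(F_{<n}^\vee\otimes_AX)=\Ext_A^\delta(F_{<n},X)$ is zero. By
\eqref{eq:inj}, so is its image in $\Ext_A^\delta(X,X)$. By \eqref{eq:tri},
$\alpha=\beta w$ for some $w\in\pi_{1-\delta}\cS(X,X)$. Then
$\res(\tr w)=\ev(\alpha)\ne0$.
\end{proof}

\section{$K_2$-regularity and complete intersections}

The endomorphism in Proposition \ref{prop:trace} usually has negative
degree, whereas Corollary \ref{cor:lift} needs a positive one. In this
section we bridge the gap with the cohomology operator of Gulliksen and
Eisenbud; see \cite{Eis}. The object $X$ below corresponds to the usual
Koszul matrix factorization.

\begin{lem}\label{lem:chi}
Let $A=Q/(f)$, where $Q$ is a Noetherian local ring and $f\in\fm_Q^2$ is a
nonzerodivisor. There is a natural transformation
$\chi\colon\mathrm{id}\to[2]$ of exact endofunctors of $\cS$, and a
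nonperfect object $X$ of $\cD$, such that $\chi_X$ is invertible in $\cS$.
\end{lem}

\begin{proof}
The $A$-bimodule $A\otimes_QA$ has homology $A$ in degree $0$ and
$(f)/(f^2)\cong A$ in degree $1$, and no other homology. Tensoring its
truncation triangle with a complex $Y$ of $A$-modules gives a natural
triangle
\[
Y[1]\to A\otimes_QY\to Y\xrightarrow{\ \chi_Y\ }Y[2].
\]
The transformation $\chi$ restricts to $\cD$ and descends to $\cS$. If $Y$
is in $\cD$ and is perfect over $Q$, then $A\otimes_QY$ is in $\cP$, so
$\chi_Y$ is invertible in $\cS$.

Let $x_1,\dots,x_r$ generate $\fm_Q$, and write $f=\sum x_iy_i$ with
$y_i\in\fm_Q$. Let $X$ be the Koszul complex over $Q$ with exterior
generators $e_i$ and $de_i=x_i$. The dg algebra
$Q'=Q\oplus Q\varepsilon$, with $d\varepsilon=f$, is quasi-isomorphic to
$A$. It acts on $X$, with $\varepsilon$ acting as multiplication by
$\sum y_ie_i$. In this way $X$ becomes an object of $\cD$ which is perfect
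over $Q$. On $k\otimes_QX$, both the differential and the action of
$\varepsilon$ vanish. Hence
\[
k\otimes_AX\simeq k\otimes_{k\oplus k\varepsilon}(k\otimes_QX)
\]
is a nonzero sum of shifts of $k\otimes_{k\oplus k\varepsilon}k$, which has
homology in every even degree $\ge0$. So $X$ is not perfect over $A$.
\end{proof}

\begin{prop}\label{prop:nonzero}
Let $A=Q/(f)$ be as in Lemma \ref{lem:chi}, and let $\delta=\depth A$. Then
$\cN_i(\Perf_\fm(A))\ne0$ for every $i\ge0$ with $i\equiv\delta\pmod 2$.
\end{prop}

\begin{proof}
Composition with $\chi$ is a map of $\cS$-bimodules
$\cS(-,-)\to\cS(-,-)[2]$. It induces an operator
$\chi_*\colon THH_j(\cS)\to THH_{j-2}(\cS)$ which satisfies
$\chi_*\tr(\nu)=\tr(\chi_Y\nu)$ for every $\nu\in\pi_j\cS(Y,Y)$.

Take $X$ as in Lemma \ref{lem:chi} and $w$ as in Proposition
\ref{prop:trace}. Put $r=(i+\delta)/2$ and $\nu=\chi_X^{-r}w$. This
endomorphism has degree $1-\delta+2r=i+1$. Since
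$\chi_*^r\tr(\nu)=\tr(w)\ne0$, we have $\tr(\nu)\ne0$. Since $i+1\ge1$,
Corollary \ref{cor:lift}(2) shows that $\tr(\nu)$ comes from
$\cN_{i+1}(\cS)$. This group is therefore nonzero, and Lemma
\ref{lem:shift} finishes the proof.
\end{proof}

\begin{thm}\label{thm:embdef}
Let $A$ be a Noetherian local ring with an isolated singularity. Suppose
that $\hA\cong Q/(f)$, where $Q$ is a Noetherian local ring and
$f\in\fm_Q^2$ is a nonzerodivisor. Then $A$ is not $K_2$-regular. If
$\depth A$ is even, then $A$ is not $K_1$-regular.
\end{thm}

\begin{proof}
If $A$ is $K_n$-regular, then $\cN_i(\Perf_\fm(\hA))=0$ for $i<n$, by
\ref{cor:compl}(1) and \ref{prop:N}(2). Apply Proposition
\ref{prop:nonzero} to $\hA$, which has the same depth as $A$. The group is
nonzero for $i=0$ if the depth is even, and for $i=1$ if it is odd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $A$ is not regular. Choose a prime $\fp$ which is minimal
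among those for which $A_\fp$ is not regular. Then $A_\fp$ is $K_2$-regular
and has an isolated singularity. A minimal Cohen presentation writes its
completion as $R/(f_1,\dots,f_c)$, where $R$ is regular and the $f_i$ form
a regular sequence in $\fm_R^2$; here $c\ge1$. This contradicts Theorem
\ref{thm:embdef}, applied with $Q=R/(f_1,\dots,f_{c-1})$ and $f=f_c$.
\end{proof}

\begin{ex}\label{ex:sharp}
For a field $k$, the ring $k[x,y]/(xy)$ is $K_1$-regular \cite{DW}. So
Theorem \ref{thm:main} is sharp, and the parity condition in Theorem
\ref{thm:embdef} is needed. On the other hand, the normal surface
$\Z_p[x,y]/(xy-p^2)$ is not $K_1$-regular.
\end{ex}

\begin{ex}
Theorem \ref{thm:embdef} is not confined to complete intersections. Let $Z$
be a smooth projective variety over any field, with homogeneous coordinate
ring $C$. If a form $f$ of degree at least $2$ cuts out a smooth divisor in
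$Z$, then $C/(f)$ is not $K_2$-regular.
\end{ex}

\section{Singularities of embedding codimension one}

A complete local ring of dimension $d$ and embedding dimension $d+1$ need
not be a hypersurface, as it may have associated primes of smaller
dimension. In this section we use descent to exclude them.

\begin{thm}\label{thm:codim1}
Let $A$ be a Noetherian local ring of dimension $d$ with an isolated
singularity of embedding dimension $d+1$. Then $A$ is not $K_2$-regular.
\end{thm}

The proof uses a relative form of the character. Given ring maps
$\Lambda\to P\to B\to W$, with $W$ regular Noetherian or zero, put
\[
Y(B,W/P)=\fib\bigl(HH(B/P)\to HH(W/P)\bigr).
\]
Because $\cN(W;M)=0$, the character induces a map
\[
\rho\colon\cN(B;M)\to Y(B,W/P)\otimes_\Lambda M,
\]
natural in $M$ and in the sequence $P\to B\to W$. If $B=P/I$, then
$\pi_1Y(B,W/P)$ is the cokernel of $I/I^2\to HH_2(W/P)$.

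\begin{lem}\label{lem:node}
Let $\Lambda$ be regular Noetherian. Put $P=\Lambda[a,b]$, $B=P/(ab)$ and
$W=P/(a)\times P/(b)$. There is a class $c\in\cN_1(B)$ such that $\rho(c)$
is represented by
\[
(ab,0)\in(a)/(a^2)\oplus(b)/(b^2)=HH_2(W/P).
\]
\end{lem}

\begin{proof}
The rings $B$, $P/(a)$, $P/(b)$ and $\Lambda$ form a Milnor square, and
$\cN$ vanishes on the last three. By Theorem \ref{thm:descent}, the
character identifies $\cN(B)$ with
\[
F=\fib\bigl(THH(B)\to THH(P/(a))\times_{THH(\Lambda)}THH(P/(b))\bigr).
\]
This is a bounded below $THH(P)$-module. Its base change
$\bar F=F\otimes_{THH(P)}P$ is the fiber of $HH(B/P)\to\Pi$, where $\Pi$ is
the corresponding pullback for $HH(-/P)$. The map $\rho$ is the composite
$F\to\bar F\to Y(B,W/P)$.

The map $(a)/(a^2)\oplus(b)/(b^2)\to(a,b)/(a,b)^2$ is onto, and it kills
$(ab,0)$. So the Mayer--Vietoris sequence shows that $\Pi$ is connective,
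that $\pi_0\Pi=B$ and $\pi_1\Pi=0$, and that $(ab,0)$ lifts to $\pi_2\Pi$.
Hence $\bar F$ is $1$-connective, and the boundary of this lift is a class
$\bar c\in\pi_1\bar F$. Since $THH(P)\to P$ is an isomorphism on $\pi_0$,
the modules $F$ and $\bar F$ have the same lowest nonzero homotopy group.
Thus $\pi_1F\cong\pi_1\bar F$, and we let $c$ correspond to $\bar c$.
\end{proof}

\begin{lem}\label{lem:vanish}
Let $A$ be a $K_2$-regular local ring with an isolated singularity. Write
$\hA=R/I$ with $R$ a complete regular local ring, and take $\Lambda=R$. If
$W$ is finite over $\hA$ and is regular or zero, then
$\rho\colon\cN_i(\hA)\to\pi_iY(\hA,W/R)$ is zero for $i\le1$. Moreover,
$\hA$ is reduced.
\end{lem}

\begin{proof}
The complex $Y=Y(\hA,W/R)$ is bounded below, and its homology modules are
finitely generated over $R$. It is thus represented by a bounded below
complex of finite free $R$-modules. By completeness and the Mittag-Leffler
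condition,
\[
\pi_iY=\varprojlim\nolimits_s\pi_i(Y\otimes_RR/\fm_R^s).
\]
The map from $\cN_i(\hA)$ to the $s$th term factors through
$\cN_i(\hA;R/\fm_R^s)$, which is zero for $i\le1$ by \ref{cor:compl}(2).

For $W=0$ and $i=0$, this says that $\ch\colon\cN_0(\hA)\to\hA$ is zero. By
Corollary \ref{cor:lift}(1), its image contains the nilradical.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:codim1}]
Suppose that $A$ is $K_2$-regular. Write $\hA=R/I$, where $R$ is a complete
regular local ring of dimension $d+1$ and $I\subset\fm_R^2$. By Lemma
\ref{lem:vanish} the ideal $I$ is radical. In particular $d\ge1$, since $A$
is not a field. As $R$ is factorial, the intersection of the minimal primes
of $I$ of height one is a proper principal ideal $(f)$. If $I=(f)$, we
contradict Theorem \ref{thm:embdef}. So $I$ has other minimal primes. Let
$J$ be their intersection; then $I=(f)\cap J=fJ$ and $0\ne J\ne R$.

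We first choose some curves. The punctured spectrum of a complete reduced
local ring of positive dimension is Jacobson, and its regular locus is open
and dense. So there is a prime $\fp\supset J$ such that $\dim R/\fp=1$,
$f\notin\fp$ and $(R/J)_\fp$ is regular. For the same reason, $(f)$ is the
intersection of the primes $\fq\supset(f)$ such that $\dim R/\fq=1$ and
$(R/f)_\fq$ is regular. For a finite set $T$ of such primes, put
$J_T=J\cap\bigcap_{\fq\in T}\fq$. The submodules $J_T/fJ$ of $J/fJ$ form a
filtered family with zero intersection. Since $R$ is complete, Chevalley's
lemma provides a $T$ with
\begin{equation}\label{eq:chev}
J_T\subset\fm_RJ .
\end{equation}
Let $W$ be the product of the normalizations of $R/\fp$ and of the $R/\fq$
with $\fq\in T$. It is regular, and finite over $\hA$.

Now let $h\in J$. Sending $a$ to $f$ and $b$ to $h$ maps the sequence
\[
R[a,b]\to R[a,b]/(ab)\to R[a,b]/(a)\times R[a,b]/(b)
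\]
to the sequence $R\to\hA\to W$. Here the first factor maps to the factors
of $W$ indexed by $T$, and the second to the factor indexed by $\fp$. Apply
Lemma \ref{lem:vanish} to the image in $\cN_1(\hA)$ of the class $c$ of
Lemma \ref{lem:node}. It shows that the image of $(ab,0)$ in $HH_2(W/R)$
comes from an element $fh'$ of $I$, with $h'\in J$.

For any prime $\mathfrak r$ of $R$, with residue field $k(\mathfrak r)$, we
have $HH_2(k(\mathfrak r)/R)=
\mathfrak rR_{\mathfrak r}/\mathfrak r^2R_{\mathfrak r}$. Passing to the
fraction fields of the factors of $W$, we obtain
\[
f(h'-h)\in\fq^2R_\fq\quad(\fq\in T),\qquad\qquad fh'\in\fp^2R_\fp .
\]
Because $(R/f)_\fq$ is regular, $f\notin\fq^2R_\fq$, and so $h'-h\in\fq$.
By \eqref{eq:chev}, $h'-h\in\fm_RJ$. Because $f\notin\fp$, we have
$h'\in\fp^2R_\fp$. As $h$ was arbitrary,
\[
J=\fm_RJ+(J\cap\fp^2R_\fp).
\]
By Nakayama's lemma, $J\subset\fp^2R_\fp$. This is impossible, since
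$J\ne0$ and $(R/J)_\fp$ is regular.
\end{proof}

\section{Transfers and the general regularity criterion}

The goal of this last section is the following result.

\begin{thm}\label{thm:general}
Let $A$ be a $K_n$-regular Noetherian ring. Then $A_\fp$ is regular for
every prime $\fp$ of height at most $n-2$. In particular, a Noetherian ring
is regular if and only if it is $K_n$-regular for all $n$.
\end{thm}

We first deduce it from Theorem \ref{thm:codim1} and the next proposition.
As in \cite{CHW} and \cite{GH}, the obstruction is a product of $d+1$
differentials.

\begin{prop}\label{prop:embdim}
Let $(A,\fm,k)$ be a $K_{d+2}$-regular Noetherian local ring of dimension
$d$, and let $p\ge0$ be the characteristic of $k$. Then the vector space
$V=\fm/(\fm^2+pA)$ has dimension at most $d$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:general}]
If the first assertion fails, choose $\fp$ minimal among the
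counterexamples, and let $d\le n-2$ be its height. Then $A_\fp$ is
$K_{d+2}$-regular and has an isolated singularity. By Proposition
\ref{prop:embdim} its embedding dimension is at most $d+1$, hence equal to
$d+1$. Since $A_\fp$ is $K_2$-regular, this contradicts Theorem
\ref{thm:codim1}.
\end{proof}

For the proposition we need the transfer along the origin of affine space.
Let $P=\Z[x_1,\dots,x_d]$, and regard $\Z$ as the quotient by the $x_i$.
Restriction of scalars $\Perf(\Z)\to\Perf(P)$ induces an $HH(P)$-linear map
$\tau\colon\Z=HH(\Z)\to HH(P)$. Let $\epsilon$ be a generator of
$\Tor_d^P(\Z,\Z)\cong\Z$.

\begin{lem}\label{lem:gysin}
The map $\tau\otimes_P\Z\colon\Z\otimes_P\Z\to HH(P)\otimes_P\Z$ sends
$\epsilon$ to $\pm dx_1\cdots dx_d$.
\end{lem}

\begin{proof}
By the K\"unneth formula we may assume that $d=1$. Write $x=x_1$ and
$\Omega=P\,dx$. The map $\tau$ factors $P$-linearly through the Hochschild
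homology with support
\[
E=\fib\bigl(HH(P)\to HH(P[1/x])\bigr).
\]
We have $\pi_iE=0$ for $i>0$, and $\pi_0E=\Omega[1/x]/\Omega$. In
$K$-theory, the class of $P/(x)$ is the boundary of the unit $x$, up to
sign. Applying the Dennis trace, we see that $\Z\to E$ sends $1$ to
$\pm dx/x$. As $\Z$ is connective, $\tau$ is therefore the composite of
$P$-linear maps
\[
\Z\xrightarrow{\ \pm dx/x\ }\Omega[1/x]/\Omega\to\Sigma\Omega\to HH(P).
\]
The resulting map $\Z\to\Sigma\Omega$ is, up to sign, the boundary of
$0\to\Omega\to x^{-1}\Omega\to\Z\to0$. The first map in this sequence
vanishes modulo $x$, so the boundary $\Tor_1^P(\Z,\Z)\to\Omega/x\Omega$ is
an isomorphism.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:embdim}]
Suppose that $\dim V\ge d+1$. By prime avoidance, we can find a system of
parameters $x_1,\dots,x_d$ and an element $y\in\fm$ whose images in $V$ are
linearly independent. Take $\Lambda=A$, and let $B=A\otimes_P\Z$ be the
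Koszul algebra on the $x_i$. Then $B\to k$ is a nilpotent extension. Since
$B$ is perfect over $A$, restriction of scalars is an $A$-linear functor
$\Perf(B)\to\Perf(A)$. We call the maps it induces transfers.

The class $\epsilon$ maps to
$\pi_d(\Z\otimes_Pk)=\pi_d(B\otimes_Ak)$, and from there to $THH_d(B;k)$.
Consider the product
\[
z=dy\cdot\epsilon\ \in\ THH_{d+1}(B;k).
\]
It vanishes in $THH_{d+1}(k;k)$, because $y$ maps to zero in $k$. By
Corollary \ref{cor:lift}(1), $z$ comes from $\cN_{d+1}(B;k)$. Its transfer
therefore comes from $\cN_{d+1}(A;k)$, which is zero by Proposition
\ref{prop:N}(2).

On the other hand, $HH(B)=HH(A)\otimes_{HH(P)}\Z$, and the transfer
$HH(B)\to HH(A)$ is the base change of $\tau$. In particular it is
$HH(A)$-linear. By Lemma \ref{lem:gysin}, the transfer of $z$ maps to
\[
\pm\,dy\,dx_1\cdots dx_d\ \in\ \pi_{d+1}(HH(A)\otimes_Ak).
\]
It remains to see that this class is nonzero. The Artinian ring
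$C=A/(\fm^2+pA)$ contains a field, so $C\cong k\oplus V$ by Cohen's
theorem. The normalized Hochschild complex computing $HH(C/k)\otimes_Ck$ is
the tensor algebra on $V$, with zero differential and the shuffle product.
Our class maps to the antisymmetrization of
$\pm\,y\otimes x_1\otimes\dots\otimes x_d$. This is nonzero because the
factors are linearly independent, and we have a contradiction.
\end{proof}

\end{document}
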